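# Sharp propagation of chaos for the attractive log gas at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the overdamped attractive log gas on $\mathbb T^d$, which for $d=2$ is the Keller–Segel particle system. We prove that the law of $k$ out of $N$ particles is within $Ck/N$ of the tensorized mean-field law in total variation, and that this order is optimal. The estimate holds at every inverse temperature $\beta$, including supercritical ones, before the mean-field solution blows up. For solutions relaxing to the uniform state, it holds up to time $e^{cN}$ below the linear stability threshold. It holds for all time below the threshold at which the uniform state stops minimizing the free energy. Above that threshold, uniform-in-time propagation of chaos fails.

## 1. Introduction

### 1.1. Setting

Let $d\ge1$ and $\beta_s=2\pi^{d/2}/\Gamma(d/2)$. Let $g$ be the mean-zero function on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $\hat g(\xi)=\beta_s^{-1}|\xi|^{-d}$ for $\xi\neq0$. It is smooth away from $0$, and $g+\log|x|$ is smooth near $0$. Put $W=\beta g$. After a linear change of time, the model of Chodron de Courcel, Rosenzweig and Serfaty [CRS] and its mean-field limit are

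$$dx_i=\frac1N\sum_{j\ne i}\nabla W(x_i-x_j)\,dt+\sqrt2\,dB_i,\qquad 1\le i\le N,\tag{1}$$

$$\partial_t\mu=\Delta\mu-\operatorname{div}(\mu\,\nabla W*\mu).\tag{2}$$

Four thresholds are relevant.

- $2d$ is the collapse threshold.
- $\beta_s$ is the stability threshold of the uniform state $1$.
- $\beta_u$ is the threshold below which $1$ is the only solution of $\mu\propto e^{W*\mu}$.
- $\beta_{\rm gm}$ is the largest $b$ such that $\frac b2\iint g(x-y)\,d\nu\, d\nu\le\int\nu\log\nu$ for all probability densities $\nu$.

By [CRS], $0<\beta_u\le\beta_{\rm gm}\le\min(2d,\beta_s)$, and $\beta_s>2d$ exactly when $2\le d\le10$. For $d=2$, the uniqueness theorems cited there give $\beta_u=\beta_{\rm gm}=4$, while $\beta_s=2\pi$. For $d=1$ all four thresholds equal $2$. Indeed, $\mu'=\mu\,W'*\mu$ reads $(n-\frac\beta2)\hat\mu(n)=\frac\beta2\sum_{0<l<n}\hat\mu(l)\hat\mu(n-l)$ for $n\ge1$, which forces $\mu=1$ if $\beta<2$.

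**Mean-field solutions.** A probability solution of (2) is *regular* if it is continuous, smooth for $t>0$, and $\sup_t\|\log\mu^t\|_{W^{2,\infty}}<\infty$. It *relaxes* if it is regular on $[0,\infty)$ and $\|\log\mu^t\|_{W^{2,\infty}}\le Ce^{-ct}$.

By [CRS, Theorem 1 and §5] and the maximum principle, a datum with $\log\mu^0\in W^{2,\infty}$ generates a solution that is regular on $[0,T]$ for every $T$ before its blow-up time. This solution relaxes if $\beta<\beta_u$. It also relaxes if $\beta<\beta_s$ and $\|\mu^t-1\|_{L^2}$ is small enough at some time.

**Particle laws.** Fix an even, nonnegative, smooth, compactly supported mollifier $\rho_\varepsilon$. A subscript $\varepsilon$ on a potential denotes convolution with $\rho_\varepsilon$. Uniformly in small $\varepsilon\ge0$,

$$|\nabla W_\varepsilon(x)|\le C/|x|,\qquad -C\le W_\varepsilon\le W+C.\tag{3}$$

Let $f^t_\varepsilon$ be the law of (1) with $W_\varepsilon$ in place of $W$. We write $f_N^t$ for any weak limit point of $f^t_\varepsilon$ as $\varepsilon\to0$ with $N$ and $t$ fixed, and $f^t_{N,k}$ for its $k$-particle marginal. For $\beta<2d$, Section 7 shows that every entropy solution of the Liouville equation, the notion used in [BJW, CRS], equals this limit. Relative entropy $H(\cdot\,|\,\cdot)$ is not divided by $N$.

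### 1.2. Previous results

Bresch, Jabin and Wang [BJW] proved $N^{-1}H(f_N^t|(\mu^t)^{\otimes N})\le C_TN^{-\gamma}$ on bounded time intervals, for $\beta<2d$ and some $\gamma>0$. Compactness results in the plane reach the critical value [FJ, T].

Theorem 4 of [CRS] makes the bound $N^{-\gamma}$ uniform in time. It assumes that $\log\mu^0$ is small and that $\beta<\beta_i$, the threshold of a modulated logarithmic Hardy–Littlewood–Sobolev inequality. Testing that inequality on product laws gives $\beta_i\le\beta_{\rm gm}$. The same theorem rules out a uniform entropy stability estimate for $\beta>\beta_s$.

Delgadino, Gvalani and Rosenzweig [DGR1] reached the scale $1/N$ in the modulated free energy method for the attractive gas at sufficiently small $\beta$. The repulsive case is treated in [DGR1, WZ]. In [DGR2] they bounded the equilibrium partition function uniformly in $N$ for $\beta<\beta_{\rm gm}$ and $d\ge2$. That paper reports companion work on equilibrium marginals. It also reports forthcoming work of Lei and Rosenzweig, which we do not use, giving $\beta_{\rm gm}=2d$ for $2\le d\le10$ and $\beta_{\rm gm}=\beta_s$ for $d\ge12$.

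For dynamics, the rate $k/N$ is known for bounded or Lipschitz forces [L, LL, HR], and for divergence-free $W^{-1,\infty}$ forces at high temperature [W]. The duality method [BDJ, KJ] treats square-integrable forces of either sign on bounded time intervals; $\nabla g$ is square integrable only for $d\ge3$. Exponentially long time scales have been reached for regular interactions [M, CC].

### 1.3. New results

**Theorem 1.** Let $d\ge1$, let $\mu$ solve (2), and let $f_N^0=(\mu^0)^{\otimes N}$. Consider three cases.

- **(A)** $\beta>0$ is arbitrary, $\mu$ is regular on $[0,T]$, and $0\le t\le T$.
- **(B)** $\beta<\beta_s$, $\mu$ relaxes, and $0\le t\le e^{cN}$.
- **(C)** $\beta<\beta_{\rm gm}$, $\mu$ relaxes, and $0\le t<\infty$.

In each case there are $C,c>0$ and $p>1$, independent of $N,k,t$, such that

$$\|f^t_{N,k}-(\mu^t)^{\otimes k}\|_{TV}\le C\,\frac kN\qquad(1\le k\le N).\tag{4}$$

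If also $\beta<2d$, which is automatic in (C), then

$$\int\Big(\frac{f_N^t}{(\mu^t)^{\otimes N}}\Big)^p\,d(\mu^t)^{\otimes N}\le C,\tag{5}$$

and every entropy solution $\tilde f_N$, with any initial law, satisfies

$$H\big(\tilde f_N^t\,|\,(\mu^t)^{\otimes N}\big)\le C\Big(H\big(\tilde f_N^0\,|\,(\mu^0)^{\otimes N}\big)+1\Big).\tag{6}$$

**Theorem 2 (sharpness).**

(i) Suppose $\beta>\beta_{\rm gm}$ or $\beta\ge2d$. There is $c>0$ such that, for all large $N$ and every bounded symmetric density $f_N^0$,
$$\liminf_{t\to\infty}\|f_{N,2}^t-1\|_{TV}\ge c.$$

(ii) Let $\beta>0$, $t>0$ and $f_N^0=1$. There is $c>0$ such that $\|f_{N,k}^t-1\|_{TV}\ge ck/N$ for all large $N$ and all $2\le k\le N$.

Case (C) improves [CRS, Theorem 4] in four ways.

- The entropy per particle is $O(1/N)$ instead of $O(N^{-\gamma})$. This is optimal by Theorem 2(ii) and Pinsker's inequality.
- Marginals converge at the optimal rate $k/N$. Even the optimal entropy bound gives only $\sqrt{k/N}$ by subadditivity.
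- The temperature threshold is optimal. Only the single value $\beta=\beta_{\rm gm}$ is left open, and only when $\beta_{\rm gm}<2d$.
- The initial datum need not be small. For $\beta<\beta_u$, every datum with $\log\mu^0\in W^{2,\infty}$ is allowed.

In particular, **for $d=1,2$, estimate (4) holds uniformly in time for all such data if and only if $\beta<2d$.**

Cases (A) and (B) go beyond the collapse threshold. To our knowledge, they give the first rate of propagation of chaos for the Keller–Segel system without cutoff at critical or supercritical mass. For $d=2$ and $4\le\beta<2\pi$, chaos along a relaxing solution lasts for a time $e^{cN}$ and is eventually lost.

### 1.4. Method and credits

We stop the system when its empirical measure leaves a fixed weak neighbourhood of $\mu^t$. Inside this neighbourhood the short-range attraction has a bounded partition function at every temperature. We propagate an $L^p$ norm of the stopped law, with an exponent that decreases in time. A general lemma on symmetric functions converts this bound into the rate $k/N$.

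The modulated Gibbs weight and the splitting of $W$ come from [BJW]. Excluding crowded configurations and splitting indices at random are also the basis of [DGR2]. The varying exponent follows Gross's proof of hypercontractivity. Lemma 6 is an $L^p$ substitute for the $L^2$ orthogonality of correlations used in [BDJ], and its proof is in the spirit of Pisier's and Bourgain's bounds on Hoeffding projections. Backward linearized equations are used similarly in [DT, WZ].

## 2. Static estimates

Write $X=(x_1,\dots,x_N)$ and $\mu_N=\frac1N\sum_i\delta_{x_i}$. Let $E_\mu$ denote expectation under $\mu^{\otimes N}$. For a symmetric kernel $a$, set

$$Q_\mu[a]=\frac1{2N}\sum_{i\ne j}a(x_i,x_j)-\sum_i\int a(x_i,y)\,d\mu(y)+\frac N2\iint a\,d\mu\, d\mu .$$

An even function $w$ is identified with the kernel $w(x-y)$. Define

$$K(x)=\sum_{\xi\ne0}e^{-|\xi|}e^{2\pi i\xi\cdot x},\qquad\|\nu\|_*^2=\iint K(x-y)\,d\nu\, d\nu,\qquad\Omega(\mu,\delta)=\{X:\|\mu_N-\mu\|_*\le\delta\},$$

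and $\ell_\eta(x)=\log_+(\eta/|x|)$. We use the Marcinkiewicz–Zygmund inequality for centred i.i.d. variables:

$$\|Y_1+\dots+Y_n\|_q\le C_q\sqrt n\,\|Y_1\|_q,\qquad 2\le q<\infty.\tag{MZ}$$

**Lemma 3.** Let $\mu$ be a probability density.

(i) For $2\le q<\infty$, $\ \|Q_\mu[a]\|_{L^q(\mu^{\otimes N})}\le C_q\|a\|_{L^q(\mu^{\otimes2})}$.

(ii) There are universal constants $c_0\in(0,\frac1{20}]$ and $C_0$ such that, if $\sup_y\|a(\cdot,y)\|_{L^4(\mu)}\le c_0$, then
$$E_\mu\big[1_Ae^{|Q_\mu[a]|}\big]\le C_0,\qquad A=\Big\{X:\int e^{4\int|a(x,y)|d\mu_N(y)}d\mu(x)\le4\Big\}.$$

*Proof.* Let $\bar a$ be $a$ centred under $\mu$ in each variable. Then
$$Q_\mu[a]=\frac1{2N}\sum_{i\ne j}\bar a(x_i,x_j)+\Big(\frac12\iint a\,d\mu\, d\mu-\iint a\,d\mu_N\,d\mu\Big).$$
The bracket has $L^q$ norm at most $\frac32\|a\|_q$, and in (ii) it is bounded by $\frac32c_0$.

For $I\subset\{1,\dots,N\}$, put $\phi_I(x)=\frac2N\sum_{j\notin I}\bar a(x,x_j)$ and $\Sigma_I=\sum_{i\in I}\phi_I(x_i)$. The first term above is the average of $\Sigma_I$ over all $I$. By convexity, and by changing $a$ to $-a$, it suffices to bound $\|\Sigma_I\|_q$ and $E_\mu[1_Ae^{\Sigma_I}]$ for fixed $I$. Applying (MZ) first in $i$ and then in $j$ proves (i).

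In (ii) we have $|\bar a|\le|a|+3c_0$, so $A\subset A_I=\{\int e^{2|\phi_I|}d\mu\le9\}$. The event $A_I$ depends only on $(x_j)_{j\notin I}$. On it, since $\int\phi_I\,d\mu=0$,
$$\int e^{\phi_I}d\mu\le1+\tfrac12\int\phi_I^2e^{|\phi_I|}d\mu\le1+\tfrac32\|\phi_I\|_{L^4(\mu)}^2 .$$
Integrating out $(x_i)_{i\in I}$ gives
$$E_\mu[1_Ae^{\Sigma_I}]\le E_\mu\exp\big(\tfrac32N\|\phi_I\|^2_{L^4(\mu)}\big).$$
By (MZ), $E_\mu\|\phi_I\|_{L^4(\mu)}\le Cc_0N^{-1/2}$. Changing one $x_j$ changes this norm by at most $16c_0/N$. By McDiarmid's inequality, $\sqrt N\|\phi_I\|_{L^4(\mu)}/c_0$ has a universal Gaussian tail bound. Taking $c_0$ small proves (ii). ∎

If $\|a\|_\infty\le c_0$, then $A$ is the whole space, and (ii) is the estimate of Jabin and Wang [JW] for bounded kernels. Since $N\|\mu_N-\mu\|_*^2=2Q_\mu[K]+K(0)$, we get

$$E_\mu\exp\big(cN\|\mu_N-\mu\|_*^2\big)\le C.\tag{7}$$

**Lemma 4.** The following bounds are uniform in $N$ and $\varepsilon\ge0$.

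(i) Let $\beta>0$ and $L,\lambda\ge1$. There are a Fejér mean $S$ of $W$ and $\delta>0$ such that, for all probability densities $\mu\le L$,
$$E_\mu\big[1_{\Omega(\mu,\delta)}e^{\lambda|Q_\mu[W_\varepsilon-S_\varepsilon]|}\big]\le C_0.$$

(ii) Let $\beta<\beta_s$. There are $r>1$, $\delta>0$ and $C$ such that, for all probability densities $\mu\le r$,
$$E_\mu\big[1_{\Omega(\mu,\delta)}e^{r|Q_\mu[W_\varepsilon]|}\big]\le C.$$

*Proof.* (i) Put $w=\lambda(W-S)$. Fejér means converge in $L^4$, so we can choose $S$ with $L\|w\|_4\le c_0$ and $e^{4L\|w\|_1}<1+3/L$. We claim that, for small $\delta$, every probability measure $\nu$ with $\|\nu-\mu\|_*\le\delta$ satisfies
$$\int e^{4|w|*\nu}\,dx\le1+3/L.\tag{8}$$
By Jensen's inequality, (8) then also holds for $w_\varepsilon$. Hence $\int(e^{4|w_\varepsilon|*\nu}-1)\,d\mu\le3$, and Lemma 3(ii) gives (i).

To prove (8), write $w=\tilde w+\lambda\beta\ell_\eta$ with $\tilde w$ continuous. Put $m=1/(8\lambda\beta)$, and let $\eta$ be so small that $L|B(0,2\eta)|\le m/2$. Continuous functions are uniform limits of trigonometric polynomials. Hence, for $\delta$ small depending on $\eta$,
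$$\sup_x\nu(B(x,\eta))\le m,\qquad|\tilde w|*\nu\le L\|\tilde w\|_1+\eta .$$
The measure $m^{-1}\nu|_{B(x,\eta)}$ has mass at most one, so convexity gives
$$e^{4\lambda\beta\,\ell_\eta*\nu}\le1+m^{-1}(e^{\ell_\eta/2}-1)*\nu .$$
The left side of (8) is therefore at most $e^{4L\|\tilde w\|_1+4\eta}(1+C\eta^d/m)$. This tends to $e^{4L\|w\|_1}$ as $\eta\to0$, which proves (8).

(ii) Choose $r>1$ with $r^6\beta<\beta_s$. Apply (i) with $L=r$ and $\lambda=r^2/(r-1)$. By Hölder's inequality, it remains to bound $E_\mu[1_\Omega\exp(r^2|Q_\mu[S_\varepsilon]|)]$, where $\Omega=\Omega(\mu,\delta)$.

Let $\mathcal V\subset L^2(dx)$ be the finite-dimensional space of real trigonometric polynomials with frequencies among those of $S$. Let $Z$ be the projection of $\sqrt N(\mu_N-\mu)$ on $\mathcal V$. Then
$$|Q_\mu[S_\varepsilon]|\le\frac{\beta}{2\beta_s}|Z|^2+\|S\|_\infty,\qquad |Z|\le C_S\delta\sqrt N\ \text{ on }\Omega .$$
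Choose unit vectors $\varphi_1,\dots,\varphi_J\in\mathcal V$ such that $|z|\le r\max_j\langle z,\varphi_j\rangle$ on $\mathcal V$. Each $\varphi_j$ is bounded and has variance at most $r$ under $\mu$. For $\delta$ small, Bernstein's inequality gives
$$\mu^{\otimes N}(|Z|\ge s)\le Je^{-s^2/(2r^4)}\qquad(0\le s\le C_S\delta\sqrt N).$$
Since $r^2\beta/\beta_s<r^{-4}$, the required bound follows. ∎

## 3. An $L^p$ bound for the stopped system

In Sections 3–5 we assume the hypotheses of (A) or (B) on $\beta$ and $\mu$. Those of (C) imply those of (B).

Fix $N\ge 2$ and a finite horizon $t_*$, equal to $T$ in (A) and arbitrary otherwise. Let $X^t$, $t\le t_*$, be the regularized system started from $(\mu^0)^{\otimes N}$. We take $\varepsilon>0$ small depending on $N$ and $t_*$, and in particular

$$\varepsilon\le N^{-2},\qquad N(1+t_*)\|W_\varepsilon-W\|_1^2\le1.\tag{9}$$

**All constants are independent of $N$, $t_*$ and $\varepsilon$.**

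Set $\Omega_t=\Omega(\mu^t,\delta)$ and $\mathcal A_t=\{X^s\in\Omega_s\text{ for all }s\le t\}$. Let $F^t$ be the density of $\mathbb P(X^t\in\cdot\,,\mathcal A_t)$ with respect to $(\mu^t)^{\otimes N}$. It is symmetric and vanishes outside $\Omega_t$. Its norms are taken under $(\mu^t)^{\otimes N}$.

**Proposition 5.** There are $\delta,c,C>0$ and $p\in(1,2]$ such that, for $t\le t_*$,
$$\|F^t\|_p\le C,\qquad\mathbb P(\mathcal A_t^c)\le C(1+t)e^{-cN}.$$

We use two instances of Hölder's inequality. Suppose $F\ge0$ vanishes outside $\Omega$, let $J_p=E[F^pe^{-(p-1)Q}]$, and let $1<p_1<p<p_0$. Then

$$J_p\le\|F\|_{p_0}^p\,E\Big[1_\Omega e^{-\frac{(p-1)p_0}{p_0-p}Q}\Big]^{1-p/p_0},\tag{10}$$

$$\|F\|_{p_1}^{p_1}\le J_p^{p_1/p}\,E\Big[1_\Omega e^{\frac{(p-1)p_1}{p-p_1}Q}\Big]^{1-p_1/p}.\tag{11}$$

The coefficient of $Q$ in (10) tends to $0$ as $p\downarrow1$. The one in (11) tends to $1$ as $p_1\downarrow1$.

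*Proof of Proposition 5.*

**Step 1: a differential inequality.** Let $\chi\ge0$ be smooth and vanish exactly on $(-\infty,\delta^2]$. Put $\kappa^t=\chi(\|\mu_N-\mu^t\|_*^2)$. Let $\mathbf b$ be the drift of $X^t$. For $\Lambda>0$, let $f$ solve
$$\partial_tf=\Delta f-\operatorname{div}(\mathbf bf)-\Lambda\kappa f,\qquad f^0=(\mu^0)^{\otimes N}e^{-\Lambda\kappa^0}.$$
It is positive, continuous, and smooth for $t>0$. By the Feynman–Kac formula, $f^t\downarrow F^t(\mu^t)^{\otimes N}$ almost everywhere as $\Lambda\to\infty$.

Let $S$ be a fixed Fejér mean of $W$, or $S=0$. Define
$$w=W_\varepsilon-S_\varepsilon,\qquad Q^t=Q_{\mu^t}[w],\qquad M=(\mu^t)^{\otimes N}e^{Q^t},\qquad h=f/M.$$
Put $v=\nabla W*\mu-\nabla\log\mu$, so that $\partial_t\mu+\operatorname{div}(\mu v)=0$. Let $\mathbf v=(v(x_i))_i$, and set
$$a(x,y)=(v(x)-v(y))\cdot\nabla w(x-y),$$
$$\mathbf e_i=\nabla S_\varepsilon*(\mu_N-\mu)(x_i)+\nabla(W_\varepsilon-W)*\mu(x_i).$$
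Direct differentiation gives $\nabla_iQ^t=\nabla w*(\mu_N-\mu)(x_i)$ and $(\partial_t+\mathbf v\cdot\nabla)Q^t=Q_\mu[a]$. Therefore
$$\mathbf b=\nabla\log M+\mathbf v+\mathbf e,\qquad\partial_tM+\operatorname{div}(M\mathbf v)=MQ_\mu[a].$$
It follows that
$$M(\partial_t+\mathbf v\cdot\nabla)h=\operatorname{div}(M\nabla h-Mh\,\mathbf e)-(Q_\mu[a]+\Lambda\kappa)Mh .$$
For fixed $p\in(1,2]$, integration by parts yields
$$\begin{aligned}\frac d{dt}\int h^pM&=-p(p-1)\int h^{p-2}\big(|\nabla h|^2-h\,\mathbf e\cdot\nabla h\big)M-\int\big((p-1)Q_\mu[a]+p\Lambda\kappa\big)h^pM\\&\le\int\Big((p-1)\big(\tfrac12|\mathbf e|^2+|Q_\mu[a]|\big)-p\Lambda\kappa\Big)h^pM.\end{aligned}\tag{12}$$
By (9),
$$\tfrac12|\mathbf e|^2+|Q_\mu[a]|\le V+\frac C{1+t_*},\qquad V:=C_SN\|\mu_N-\mu\|_*^2+|Q_\mu[a]|,$$
where $C_S=0$ if $S=0$.

By (3), $\|a\|_\infty\le C\|\nabla v\|_\infty\le C\|\log\mu^t\|_{W^{2,\infty}}$. Fix $r>1$, with conjugate exponent $r'$. Lemma 3(ii), (7) and Cauchy–Schwarz give
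$$E_{\mu^t}\,e^{r'V/\gamma(t)}\le C\tag{13}$$
when $\gamma$ is a sufficiently large constant. If $S=0$ and $\mu$ relaxes, we may instead take $\gamma(t)=Ce^{-ct}$.

**Step 2: propagation.** Suppose that, on an interval $[t_0,t_1]$ and for some $p_0>1$,
$$E_{\mu^t}[1_{\Omega_t}e^{r|Q^t|}]\le C,\qquad\int_{t_0}^{t_1}\gamma\le C,\qquad\|F^{t_0}\|_{p_0}\le C.\tag{14}$$
We show that $\|F^t\|_{p_1}\le C'$ on this interval. Here $p_1>1$ and $C'$ depend only on $r$, $p_0$ and the constants above.

Define $p(t)$ by $1-1/p(t)=\theta(t)=\theta_0\exp(-\int_{t_0}^t\gamma)$, with $\theta_0\le\frac12$. Put
$$y=\frac1p\log\int h^pM,\qquad\pi=\frac{h^pM}{\int h^pM}.$$
The variation of $p$ contributes $p'p^{-2}\int\pi\log(\pi/M)$ to $y'$, and $p'p^{-2}=-\gamma\theta$. By (12) and the Gibbs variational inequality,
$$\begin{aligned}y'&\le\int(\theta V-\Lambda\kappa)\pi-\gamma\theta\int\pi\log\frac\pi M+\frac C{1+t_*}\\&\le\gamma\theta\log\int\exp\Big(\frac V\gamma-\frac{\Lambda\kappa}{\gamma\theta}\Big)M+\frac C{1+t_*}.\end{aligned}$$
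As $\Lambda\to\infty$, the last integral decreases to $E_{\mu^t}[1_{\Omega_t}e^{Q^t+V/\gamma}]$. This is bounded by (13), (14) and Hölder's inequality. Integrate in time, let $\Lambda\to\infty$, and use $\int\gamma\theta\le1$. We obtain
$$J(t)^{1/p(t)}\le C\,J(t_0)^{1/p(t_0)},\qquad J(t):=E_{\mu^t}\big[(F^t)^{p(t)}e^{-(p(t)-1)Q^t}\big].$$
If $\theta_0$ is small, (10) and (14) bound $J(t_0)$. Since $\int\gamma\le C$, the exponent $p(t)$ stays bounded away from $1$. So (11) and (14) bound $\|F^t\|_{p_1}$ for a fixed $p_1$ close to $1$.

**Step 3: the choice of $S$.** In case (A), take $S$ and $\delta$ from Lemma 4(i), with $L=\sup\mu$ and $\lambda=r=2$. Since $F^0=1_{\Omega_0}$, (14) holds on $[0,T]$.

In case (B), take $r$ from Lemma 4(ii), and choose $T_0$ with $\mu^t\le r$ for $t\ge T_0$. Let $\delta$ be small enough for both parts of Lemma 4. On $[0,T_0]$ argue as in case (A). On $[T_0,t_*]$ apply Step 2 again, with $S=0$ and $\gamma=Ce^{-ct}$. This proves the bound on $\|F^t\|_p$.

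**Step 4: the exit probability.** Let $D_t=\|\mu_N^t-\mu^t\|_*^2$ and $\varphi=2K*(\mu_N-\mu)$. Then $\nabla_iD=N^{-1}\nabla\varphi(x_i)$, $|\Delta_iD|\le C/N$ and $|\partial_tD|\le C$. Moreover
$$\mathbf b\cdot\nabla D=\frac1{2N^2}\sum_{i\ne j}(\nabla\varphi(x_i)-\nabla\varphi(x_j))\cdot\nabla W_\varepsilon(x_i-x_j)$$
is bounded, by (3). Thus $D_t$ has drift bounded by a constant $C_1$. The quadratic variation of its martingale part grows at rate at most $C/N$.

Divide $[0,t]$ into at most $C(1+t)$ intervals $[s,s']$ of length at most $\delta^2/(4C_1)$. On $\mathcal A_s\setminus\mathcal A_{s'}$, either $D_s>\delta^2/4$, or the martingale rises by at least $\delta^2/2$ during $[s,s']$. By (7), the first alternative has probability at most
$$\|F^s\|_p\,\big[(\mu^s)^{\otimes N}(D_s>\delta^2/4)\big]^{1-1/p}\le Ce^{-cN}.$$
The second has probability at most $e^{-cN}$, by the exponential martingale inequality. Finally, $\mathbb P(\mathcal A_0^c)\le Ce^{-cN}$ by (7). Summing completes the proof. ∎

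## 4. The rate $k/N$

Let $q=p/(p-1)\ge2$. For a symmetric $F\in L^p(\mu^{\otimes N})$, put $F_0=E_\mu F$ and $F_1(x_1)=E_\mu[F|x_1]-F_0$.

**Lemma 6.** There are $c_p,C_p>0$, depending only on $p$, such that for $k\le c_pN$,
$$\Big\|E_\mu[F|x_1,\dots,x_k]-F_0-\sum_{i\le k}F_1(x_i)\Big\|_p\le C_p\frac kN\|F\|_p .$$

*Proof.* For $m,y\in\mathbb C$, Taylor's formula gives, with constants depending only on $q$,
$$|m+y|^q-|m|^q-q|m|^{q-2}\operatorname{Re}(\bar my)\asymp|y|^2\int_0^1(1-s)|m+sy|^{q-2}ds\asymp|m|^{q-2}|y|^2+|y|^q .$$
Hence every centred complex random variable $Y$ satisfies
$$E|m+Y|^q-|m|^q\asymp|m|^{q-2}\|Y\|_2^2+\|Y\|_q^q.\tag{15}$$

Let $n=\lfloor N/k\rfloor$. For $z\in\mathbb C$, define $T_z:L^q(\mu)\to L^q(\mu^{\otimes n})$ by
$$T_z\psi=m+\frac zn\sum_{j=1}^n(\psi(x_j)-m),\qquad m=\int\psi\,d\mu .$$
By (MZ), the $L^2$ and $L^q$ norms of $T_z\psi-m$ are at most $C_q|z|n^{-1/2}$ times those of $\psi-m$. By (15), $T_z$ is therefore a contraction for $|z|\le R:=c_q\sqrt n$. By Fubini's theorem, so is $T_z^{\otimes k}:L^q(\mu^{\otimes k})\to L^q(\mu^{\otimes nk})$.

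Let $\|\phi\|_{L^q(\mu^{\otimes k})}\le1$, and let $\phi=\sum_{I\subset\{1,\dots,k\}}\phi_I$ be its Hoeffding decomposition. Thus $\phi_I$ depends only on $(x_i)_{i\in I}$ and is centred in each of these variables. The function $T_z^{\otimes k}\phi_I$ is $z^{|I|}$ times an average of copies of $\phi_I$, each evaluated at distinct coordinates. Since $F$ is symmetric,
$$\Pi(z):=E_\mu[F\,T_z^{\otimes k}\phi]=\sum_Iz^{|I|}E_\mu[F\phi_I].$$
This polynomial is bounded by $\|F\|_p$ on $|z|\le R$. Choose $c_p$ so that $R\ge2$. Cauchy's estimates give
$$|\Pi(1)-\Pi(0)-\Pi'(0)|\le2R^{-2}\|F\|_p .$$
Here $\Pi(1)=E_\mu[F\phi]$, $\Pi(0)=F_0E_\mu\phi$, and $\Pi'(0)=\sum_{i\le k}E_\mu[F_1(x_i)\phi]$. The lemma follows by duality. ∎

It remains to estimate $F_1^t$. Fix $\alpha=1-\frac1{2q}$, and set
$$a_\phi(x,y)=(\nabla\phi(x)-\nabla\phi(y))\cdot\nabla W(x-y),\qquad\mathcal L_\nu\phi(x)=\int a_\phi(x,y)\nu(y)\,dy .$$
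Define $a^\varepsilon_\phi$ and $\mathcal L^\varepsilon_\nu$ in the same way with $W_\varepsilon$. By (3),
$$|a_\phi|+|a_\phi^\varepsilon|\le C\|\nabla\phi\|_{C^\alpha}|x-y|^{-1/(2q)},\qquad\|\mathcal L_\nu\phi\|_\infty\le C\|\nu\|_\infty\|\nabla\phi\|_{C^\alpha}.\tag{16}$$

Also $\mathcal L_\mu\phi=\nabla\phi\cdot\nabla W*\mu-\sum_j\partial_jW*(\mu\,\partial_j\phi)$. Convolution with $\nabla W$ is bounded on $C^\alpha$: the kernel is integrable if $d\ge2$, and the operator is a multiple of the Hilbert transform if $d=1$. Thus $\mathcal L_{\mu^s}$ maps $C^{1,\alpha}$ boundedly to $C^\alpha$, and
$$\|(\mathcal L^\varepsilon_{\mu^s}-\mathcal L_{\mu^s})\phi\|_\infty\le C\varepsilon^\alpha\|\nabla\phi\|_{C^\alpha}.\tag{17}$$
For smooth $\varphi$ and $t\le t_*$, Duhamel iteration gives a classical solution on $[0,t]$ of
$$\partial_s\phi+\Delta\phi+\mathcal L_{\mu^s}\phi=0,\qquad\phi^t=\varphi .\tag{18}$$

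**Lemma 7.** With $n(s)=\|\nabla\phi^s\|_{C^\alpha}$, we have $\sup_{s\le t}\|\phi^s\|_\infty+\int_0^tn(s)\,ds\le C\|\varphi\|_\infty$.

*Proof.* By (16), $\|\phi^s\|_\infty\le\|\varphi\|_\infty+C\int_s^tn$. Duhamel's formula gives
$$n(s)\le\omega(t-s)\|\varphi\|_\infty+C\int_s^t\omega(\sigma-s)\|\mu^\sigma\|_\infty\, n(\sigma)\,d\sigma,\tag{19}$$
with $\omega(s)=Cs^{-(1+\alpha)/2}$. On time intervals of bounded length, the singular Gronwall lemma gives $n(s)\le C\omega(t-s)\|\varphi\|_\infty$. This settles case (A).

In case (B), $\Delta+\mathcal L_1$ generates the semigroup with multiplier $\exp(-4\pi^2|\xi|^2(1-\hat W(\xi))s)$, and $\hat W\le\beta/\beta_s<1$. Its norm from $L^\infty$ to the seminorm $\|\nabla\cdot\|_{C^\alpha}$ is at most some $\tilde\omega(s)$ with $\tilde\omega\in L^1(0,\infty)$. For $s\le1$ this follows from the previous paragraph with $\mu=1$. For $s\ge1$ it follows by summing the Fourier series.

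Duhamel's formula for this semigroup gives (19) with $\tilde\omega$ in place of $\omega$ and $\mu^\sigma-1$ in place of $\mu^\sigma$. Choose $T_1$ with $C\|\tilde\omega\|_1\sup_{\sigma\ge T_1}\|\mu^\sigma-1\|_\infty\le\frac12$. If $t>T_1$, integration gives $\int_{T_1}^tn\le2\|\tilde\omega\|_1\|\varphi\|_\infty$. The remaining interval has bounded length. ∎

**Proof of (4) in cases (A) and (B).** Let $\|\varphi\|_\infty\le1$. Itô's formula, symmetrization and (18) give
$$d\langle\mu_N^s-\mu^s,\phi^s\rangle=\Big(\frac1NQ_{\mu^s}[a^\varepsilon_{\phi^s}]+\mathrm{err}_s\Big)ds+\frac{\sqrt2}N\sum_i\nabla\phi^s(x_i)\cdot dB_i,\tag{20}$$
where $\mathrm{err}_s=\langle\mu_N^s-\frac12\mu^s,(\mathcal L^\varepsilon_{\mu^s}-\mathcal L_{\mu^s})\phi^s\rangle$. By (9) and (17), $|\mathrm{err}_s|\le Cn(s)/N$. By Proposition 5, Lemma 3(i) and (16),
$$\mathbb E\big[1_{\mathcal A_s}|Q_{\mu^s}[a^\varepsilon_{\phi^s}]|\big]\le C\|F^s\|_p\|a^\varepsilon_{\phi^s}\|_{q}\le Cn(s).$$

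Stop (20) at the minimum of $t$ and $\inf\{s:X^s\notin\Omega_s\}$, and take expectations. The initial term has mean zero. Lemma 7 gives
$$\Big|\int\varphi F_1^t\,d\mu^t\Big|=\big|\mathbb E[1_{\mathcal A_t}\langle\mu_N^t-\mu^t,\varphi\rangle]\big|\le\frac CN+C\,\mathbb P(\mathcal A_t^c).$$
Since $\varphi$ is arbitrary, the right side bounds $\|F_1^t\|_{L^1(\mu^t)}$.

We have $F_0^t=1-\mathbb P(\mathcal A_t^c)$, and the stopped and unstopped laws differ by a measure of mass $\mathbb P(\mathcal A_t^c)$. For $k\le c_pN$, Lemma 6 therefore bounds the total variation distance between the $k$-marginal of $f_\varepsilon^t$ and $(\mu^t)^{\otimes k}$ by
$$Ck\big(N^{-1}+(1+t)e^{-cN}\big).$$
This is at most $Ck/N$ in case (A), and for $t\le e^{cN/2}$ in case (B). For $k>c_pN$, (4) is trivial. Total variation is weakly lower semicontinuous, so we may let $\varepsilon\to0$. ∎

## 5. The subcritical case and uniformity in time

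Let $G_\varepsilon=\exp\big(\frac1{2N}\sum_{i\ne j}W_\varepsilon(x_i-x_j)\big)=e^{Q_1[W_\varepsilon]}$ and $G=G_0$. By (3),
$$e^{-CN}\le G_\varepsilon\le e^{CN}G.$$
The regularized system is reversible with respect to $G_\varepsilon$. So $f_\varepsilon^t/G_\varepsilon$ evolves by a symmetric Markov semigroup, which contracts every $L^p(G_\varepsilon)$.

For symmetric $\Psi\ge0$ and even $w$, convexity of the exponential gives the classical inequality
$$\int\Psi\,e^{\frac1{2N}\sum_{i\ne j}w(x_i-x_j)}dX\le\int\Psi\,e^{\frac12\sum_{j\ge2}w(x_1-x_j)}dX.\tag{21}$$
In particular, $\int G^r\le C^N$ if $0<r\beta<2d$.

**Proof of (5) in cases (A) and (B).** Let $\beta<2d$, and fix $r>1$ with $r\beta<2d$. Contraction in $L^\infty$ gives $f^t_\varepsilon\le C^NG$. So $R^t=f_\varepsilon^t/(\mu^t)^{\otimes N}-F^t\ge0$ satisfies $\|R^t\|_r\le C^N$. By Proposition 5, $\|R^t\|_1\le Ce^{-cN/2}$ whenever $t\le Ce^{cN/2}$. Interpolation bounds $\|R^t\|_p$ for a fixed $p$ close to $1$. This proves (5) for $f^t_\varepsilon$, and hence for $f_N^t$ by lower semicontinuity. ∎

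For $d\ge2$, the bound on the positive power in the next lemma is the main theorem of [DGR2]. We include a proof for all $d$.

**Lemma 8.** If $\beta<\beta_{\rm gm}$, there is $s>0$ with $\sup_N\int(G^{1+s}+G^{-s})<\infty$.

*Proof.* We first show that
$$\limsup_{N\to\infty}\frac1N\log\int G\le0\qquad\text{for every }\beta<\beta_{\rm gm}.\tag{22}$$
Write $W=\tilde W+\beta\ell_\eta$. Then $\tilde W\le W$, and $\tilde W$ is $(C/\eta)$-Lipschitz. Apply (21) with $w=\beta\ell_\eta$, and translate so that $x_1=0$. Sanov's theorem and Varadhan's lemma, for the finite reference measure $e^{\beta\ell_\eta/2}dx$, bound the left side of (22) by
$$\sup_\nu\Big\{\frac12\iint\tilde W(x-y)\,d\nu\, d\nu-\int\nu\log\big(\nu e^{-\beta\ell_\eta/2}\big)\Big\}.$$

Let $B=B(0,\eta)$. Obtain $\tilde\nu$ from $\nu$ by spreading the mass $m=\nu(B)$ uniformly over $B$. This changes the energy by at most $Cm$. Since $\int_Be^{\beta\ell_\eta/2}=C|B|$, Jensen's inequality on $B$ gives
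$$\int\nu\log(\nu e^{-\beta\ell_\eta/2})\ge\int\tilde\nu\log\tilde\nu-Cm.$$
These constants do not depend on $\eta$. The expression in braces is therefore at most
$$C\tilde\nu(B)-(1-\beta/\beta_{\rm gm})\int\tilde\nu\log\tilde\nu\le C'\eta^d,$$
by the Gibbs variational inequality. Letting $\eta\to0$ proves (22).

For small $s$, Lemma 4(ii) bounds both integrals over $\Omega=\Omega(1,\delta)$. By (7), $|\Omega^c|\le Ce^{-cN}$. Choose $r>1$ with $r\beta<\beta_{\rm gm}$. By (22), $\int G^r\le e^{o(N)}$, so Hölder's inequality bounds $\int_{\Omega^c}G^{1+s}$ when $1+s<r$. Finally, $\int_{\Omega^c}G^{-s}\le e^{CsN}|\Omega^c|$ is bounded for small $s$. ∎

**Proof of (4) and (5) in case (C).** By dominated convergence, Lemma 8 also holds for $G_\varepsilon$ once $\varepsilon$ is small depending on $N$. Choose $t_N=C\log N$ such that $\|\log\mu^t\|_\infty\le1/N$ for $t\ge t_N$. For such $t$ we have $e^{-1}\le(\mu^t)^{\otimes N}\le e$.

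We have already proved (5) for $f^t_\varepsilon$ up to time $t_N$. Hence $\int(f_\varepsilon^{t_N})^{p_0}\le C$ for some $p_0>1$. Apply (10) under Lebesgue measure, with $Q=\log G_\varepsilon$ and $\Omega$ the whole space. By Lemma 8, for $p$ close to $1$,
$$\int(f_\varepsilon^t)^pG_\varepsilon^{1-p}\le C\qquad\text{at }t=t_N.$$
The left side is nonincreasing in $t$. By (11) and Lemma 8, $\int(f_\varepsilon^t)^{p_1}\le C$ for some $p_1>1$ and all $t\ge t_N$. This proves (5) for $f^t_\varepsilon$ at all times.

Now repeat the proof of (4) without stopping, with $F^t=f_\varepsilon^t/(\mu^t)^{\otimes N}$. The terms $\mathbb P(\mathcal A_t^c)$ disappear. Letting $\varepsilon\to0$ gives (4) and (5) for all $t$. ∎

**Proof of (6).** Let $\tilde f_\varepsilon^t$ be the regularized law started from $\tilde f_N^0$, and let $P=(\mu^t)^{\otimes N}$. The Gibbs variational inequality gives
$$H(\tilde f^t_\varepsilon|P)=H(\tilde f^t_\varepsilon|f^t_\varepsilon)+\int\log\frac{f^t_\varepsilon}P\,d\tilde f^t_\varepsilon\le\frac p{p-1}H(\tilde f^t_\varepsilon|f^t_\varepsilon)+\frac1{p-1}\log\int\Big(\frac{f^t_\varepsilon}P\Big)^pdP.$$
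The last term is bounded by (5). Both laws evolve under the same Markov semigroup, so $H(\tilde f^t_\varepsilon|f^t_\varepsilon)\le H(\tilde f_N^0|(\mu^0)^{\otimes N})$. Let $\varepsilon\to0$, using lower semicontinuity and Proposition 9 below. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

**(i)** There is $c_2>0$ with $\int G\ge e^{c_2N}$ for large $N$. If $\beta>\beta_{\rm gm}$, this follows from
$$\log\int G\ge\frac{N-1}2\iint W(x-y)\,d\nu\, d\nu-N\int\nu\log\nu$$
with a suitable $\nu$. If $\beta\ge2d$, then $\int G=\infty$. Indeed, near total collapse $G$ is comparable to a function of $d(N-1)$ relative coordinates that is homogeneous of degree $-\beta(N-1)/2$.

Apply Lemma 4(i) with $L=1$ and $\lambda=2$. On $\Omega=\Omega(1,\delta)$ we have $|Q_1[S_\varepsilon]|\le C_S(1+N\delta^2)$. After decreasing $\delta$, we get
$$\|G_\varepsilon\|_{L^2(\Omega)}\le Ce^{c_2N/2}.$$

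Fix $N$. Put $u^t=f_\varepsilon^t/G_\varepsilon$ and $m=\int u^t\,dX$. By the spectral theorem,
$$\int|\nabla u^t|^2G_\varepsilon\le t^{-1}\int(u^0)^2G_\varepsilon\le C_N/t,$$
where $C_N$ may depend on $N$ and $f_N^0$, but not on $\varepsilon$. Poincaré's inequality gives $\|u^t-m\|_{L^2(dX)}\le C_Nt^{-1/2}$. Since $\int u^tG_\varepsilon=1$, for every $R>0$ we have
$$m\int\min(G_\varepsilon,R)\le1+RC_Nt^{-1/2},\qquad f_\varepsilon^t(\Omega)\le(m+C_Nt^{-1/2})\|G_\varepsilon\|_{L^2(\Omega)}.$$
Let $\varepsilon\to0$, then $t\to\infty$, then $R\to\infty$. For large $N$ this gives
$$\limsup_{t\to\infty}\limsup_{\varepsilon\to0}f_\varepsilon^t(\Omega)\le Ce^{-c_2N/2}\le\tfrac12 .$$
Consequently $\liminf_{t\to\infty}\int\|\mu_N-1\|_*^2\,df_N^t\ge\delta^2/2$. This integral equals
$$\frac{K(0)}N+\frac{N-1}N\int K(x-y)\,d(f_{N,2}^t-1),$$
and (i) follows.

**(ii)** Take $\mu\equiv1$ and $\varphi(x)=e^{2\pi i\xi\cdot x}$ with $|\xi|=1$. The solution of (18) is $\phi^s=e^{-\lambda(t-s)}\varphi$, where $\lambda=4\pi^2(1-\beta/\beta_s)$. The kernel $a^\varepsilon_{\phi^s}$ is bounded, so Proposition 5 and Lemma 3(i) give
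$$\mathbb E|Q_1[a^\varepsilon_{\phi^s}]|^2\le C+CN^2\,\mathbb P(\mathcal A_t^c)\le C.$$
Use (20) without stopping. The initial term and the martingale are orthogonal, so
$$N\,\mathbb E|\langle\mu_N^t,\varphi\rangle|^2=e^{-2\lambda t}+8\pi^2\int_0^te^{-2\lambda s}ds+O(N^{-1/2})=1+\sigma+O(N^{-1/2}),$$
where $\sigma=8\pi^2\frac\beta{\beta_s}\int_0^te^{-2\lambda s}ds>0$.

Let $\Phi=\frac1k|\sum_{i\le k}\varphi(x_i)|^2-1$, which has mean zero under Lebesgue measure. By exchangeability, for large $N$,
$$\int\Phi\,d(f_\varepsilon^t-1)=\frac{k-1}{N-1}\big(\sigma+O(N^{-1/2})\big)\ge\frac{\sigma k}{4N}.$$
By (MZ), $\|\Phi\|_{L^{2q}(dx)}\le C$ uniformly in $k$. Hence $\|(\Phi-R)_+\|_q\le C/R$. By translation invariance, $F_1^t=0$. For $k\le c_pN$, Lemma 6 therefore gives
$$\int(\Phi-R)_+\,d(f^t_\varepsilon-1)\le\frac{Ck}{RN}+Cke^{-cN}.$$
Fix $R$ large. For large $N$ we obtain $\int\min(\Phi,R)\,d(f_\varepsilon^t-1)\ge\sigma k/(8N)$. The test function is continuous and bounded by $R$, so this inequality passes to the limit $\varepsilon\to0$. This proves (ii) for $k\le c_pN$. Larger $k$ follow because the distance is nondecreasing in $k$. ∎

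## 7. Identification of entropy solutions

Let $\beta<2d$ and fix $N$. Constants may now depend on $N$. We have $G\in L^1$, $G\ge c>0$, and $G_\varepsilon\to G$ in $L^1$.

Following [BJW], an *entropy solution* is a weakly continuous curve of probability densities $f^t=u^tG$ that solves $\partial_tf=\operatorname{div}(G\nabla u)$ in distributions and satisfies, for almost every $t$,
$$\int f^t\log u^t+4\int_0^t\!\!\int|\nabla\sqrt u|^2G\le\int f^0\log u^0<\infty .$$
Since $\int f^t\log u^t\ge-\log\int G$, an entropy solution satisfies
$$\int_0^\infty\!\!\int|\nabla\sqrt{1+u}|^2G<\infty.\tag{23}$$

**Proposition 9.** For every initial probability density $f^0$, the laws $f^t_\varepsilon$ converge weakly for each $t$ as $\varepsilon\to0$. Every entropy solution with datum $f^0$ equals this limit.

*Proof.*

**Step 1: mollification.** For small $\eta$, the average of $G$ over $B(X,\eta)$ is at most $CG(X)$. To see this, note that $G\asymp\prod_{i<j}|x_i-x_j|^{-\beta/N}$. Join $i$ and $j$ if $|x_i-x_j|\le4\eta$, and split the indices into connected components.

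Factors linking different components change by a bounded ratio on the ball. A component $I$ has diameter at most $4N\eta$. By scaling and local integrability, the average of the product of its internal factors is at most $C\eta^{-\frac\beta N\binom{|I|}2}$. This is at most a constant times the value of that product at $X$. Multiplying over the components proves the claim.

By Cauchy–Schwarz and Fubini, standard mollification $\zeta\mapsto\zeta_\eta$ on $(\mathbb T^d)^N$ is thus uniformly bounded on $L^2(G)$. Let $\mathcal H$ be the Hilbert space of $\zeta\in H^1$ with $\|\zeta\|_{\mathcal H}^2=\int(\zeta^2+|\nabla\zeta|^2)G<\infty$. Since $|\zeta-\zeta_\eta|\le\eta\int_0^1|\nabla\zeta|_{s\eta}\,ds$, we have
$$\|\zeta_\eta\|_{\mathcal H}\le C\|\zeta\|_{\mathcal H},\qquad\|\zeta-\zeta_\eta\|_{L^2(G)}\le C\eta\|\zeta\|_{\mathcal H}.\tag{24}$$

**Step 2: the resolvent.** Given $\lambda>0$ and a smooth $\psi$, let $\phi\in\mathcal H$ solve
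$$\int(\lambda\phi\zeta+\nabla\phi\cdot\nabla\zeta)G=\int\psi\zeta G\qquad\text{for all }\zeta\in\mathcal H.\tag{25}$$
The weak maximum principle gives $\|\phi\|_\infty\le\|\psi\|_\infty/\lambda$. Testing with $\phi\zeta^2$ gives
$$\|\zeta\nabla\phi\|_{L^2(G)}\le C\|\zeta\|_{\mathcal H}\tag{26}$$
for smooth $\zeta$. By (24) and Fatou's lemma, (26) holds for all $\zeta\in\mathcal H$.

For $\zeta\ge0$, (26) also holds with $\phi_\eta$ in place of $\phi$, uniformly in $\eta$. Indeed, $(\zeta-\zeta_\eta)\nabla\phi_\eta$ is controlled by (24) and $|\nabla\phi_\eta|\le C/\eta$. Moreover $\zeta_\eta(X)\le C\zeta_{4\eta}(Y)$ when $|X-Y|\le\eta$. Hence $\zeta_\eta|\nabla\phi_\eta|\le C(\zeta_{4\eta}|\nabla\phi|)_\eta$, which is controlled by Step 1 and (26).

**Step 3: uniqueness.** Let $f=uG$ be a weakly continuous probability solution satisfying (23). Put $\hat u=\int_0^\infty\lambda e^{-\lambda t}u^t\,dt$. By convexity of the Fisher information, $\zeta=\sqrt{1+\hat u}\in\mathcal H$. The equation gives
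$$\int(\lambda\hat u\,\phi_\eta+2\zeta\nabla\zeta\cdot\nabla\phi_\eta)G=\lambda\int f^0\phi_\eta .$$
By Step 2, $\zeta\nabla\phi_\eta$ is bounded in $L^2(G)$. It converges almost everywhere, hence weakly, to $\zeta\nabla\phi$. So the identity holds with $\phi$ in place of $\phi_\eta$.

Testing (25) with $\min(\hat u,R)$ and letting $R\to\infty$ shows that its left side then equals $\int\psi\hat uG$. Therefore
$$\int_0^\infty e^{-\lambda t}\int\psi f^t\,dX\,dt=\int f^0\phi .\tag{27}$$
By uniqueness of Laplace transforms, (27) determines $f^t$ from $f^0$.

**Step 4: convergence.** Suppose first that $f^0$ is bounded. Then $u_\varepsilon=f_\varepsilon/G_\varepsilon$ is uniformly bounded, and $\int_0^\infty\!\int|\nabla u_\varepsilon|^2G_\varepsilon\le C$. In particular, the curves $t\mapsto f_\varepsilon^t$ are weakly equicontinuous.

Along a subsequence, $u_\varepsilon\rightharpoonup u$ weakly-$*$ in $L^\infty$, and $\sqrt{G_\varepsilon}\nabla u_\varepsilon\rightharpoonup\sqrt G\nabla u$ in $L^2$. Since $\sqrt{G_\varepsilon}\to\sqrt G$ in $L^2$, the limit $uG$ solves the equation and satisfies (23). By Step 3 the whole family converges, and the limit satisfies (27).

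The regularized flows are $L^1$ contractions and $\phi$ is bounded. So convergence, weak continuity of the limit, and (27) extend to every probability density $f^0$. Entropy solutions also satisfy (27), and hence equal the limit. ∎
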